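# Quantum transport on all Diophantine tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a smooth periodic potential, Asch and Knauf proved two semiclassical statements near a large energy $E$: KAM quasimodes approximate Bloch eigenfunctions, and group velocities follow the classical distribution. Both hold up to a relative error $O(E^{-1/2})$. We reduce both errors to $O(E^{-1+\varepsilon})$, for every smooth potential in every dimension $d\ge2$. We first show that, at every energy, quantum and classical velocities agree on the union of all Diophantine Lagrangian tori, whatever the dynamics elsewhere. We then show that the complement of these tori has relative measure $O(E^{-1+\varepsilon})$, without analyticity or genericity assumptions.

## 1. Setting and results

Let $d\ge2$, let $\mathcal L\subset\mathbb R^d$ be a lattice, $\mathbb T=\mathbb R^d/\mathcal L$ and $V\in C^\infty(\mathbb T,\mathbb R)$. Put $\mathcal L^*=\{m: m\cdot\mathcal L\subset2\pi\mathbb Z\}$. Let $dk$ be normalized Haar measure on $\mathbb T^*=\mathbb R^d/\mathcal L^*$. We write $\mathbb T^n=(\mathbb R/2\pi\mathbb Z)^n$.

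The classical Hamiltonian is $H=\frac12|p|^2+V(q)$ on $\mathbb T\times\mathbb R^d$, with Liouville measure $\lambda$. Let $\bar v(z)$ be the time average of $p$ along the orbit of $z$, and set
$$A=(H,\bar v),\qquad \nu=A_*\lambda .$$

Let $D=-i\hbar\nabla$ and $\hat H=\frac12D^2+V$ on $L^2(\mathbb R^d)$. The Bloch fibres $\frac12(D+\hbar k)^2+V$ have eigenvalues $E_1(k)\le E_2(k)\le\cdots$ and measurably chosen orthonormal eigenfunctions $\psi_n(k)$. Let $\lambda^\hbar$ be $(2\pi\hbar)^d$ times the product of counting measure and $dk$, and set
$$v_n(k)=\hbar^{-1}\nabla E_n(k),\qquad A^\hbar(n,k)=(E_n(k),v_n(k)),\qquad \nu^\hbar=A^\hbar_*\lambda^\hbar .$$
Asch and Knauf conjectured that $\int f\,d\nu^\hbar\to\int f\,d\nu$ as $\hbar\to0$, for all $f\in C_c(\mathbb R^{1+d})$.

A *Diophantine torus* is a $C^\infty$ invariant Lagrangian torus whose flow is smoothly conjugate to a linear flow with Diophantine frequency. We impose no twist condition, no condition on the homotopy class and no uniformity of constants. We use three sets:

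- $\mathcal T$ is the union of all Diophantine tori of $H$.
- $\mathcal G$ is the union of those that are smooth graphs over $\mathbb T$.
- $\mathcal T'$ is the union of $\mathcal G$ and of those on which $m\cdot\bar v=0$ for some $m\in\mathcal L^*\setminus\{0\}$.

These are Suslin sets, hence Lebesgue measurable.

### 1.1 Previous results

The conjecture is proved in [AK1] for separable potentials and for ergodic motion. For general smooth $V$, the best results I know are the following two theorems of [AK2].

**Velocities** [AK2, Theorem 5.3]. For $f\in C_c((0,\infty)\times\mathbb R^d)$ put $f_E(e,v)=E^{-d/2}f(e/E,v/\sqrt E)$. Then
$$\mathcal E_f(E):=\limsup_{\hbar\to0}\Big|\int f_E\,d\nu^\hbar-\int f_E\,d\nu\Big|=O(E^{-1/2}).$$

**Eigenfunctions** [AK2, Theorems 3.1 and 4.1]. Fix $\delta_0\in(0,1)$ and let $I=[(1-\delta_0)E,(1+\delta_0)E]$ with $E$ large. KAM theory gives a compact union of tori $\mathcal K\subset\mathcal G\cap H^{-1}(I)$ of relative measure $1-O(E^{-1/2})$. These tori are labelled by actions $J$ in a compact set $\mathcal J$. On the torus $J$ we have $A=(K(J),\nabla K(J))$, with $K$ smooth.

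For a suitable $\alpha>1$ let
$$\Lambda(k)=\{\ell\in\mathcal L^*:\operatorname{dist}(\hbar(\ell+k),\mathcal J)\le\hbar^\alpha\}.$$
Fix $N>d+2$. Each $\ell\in\Lambda(k)$ gives a quasimode with error $\hbar^{2N}$ and energy $\tilde E_\ell(k)=K_\hbar(\hbar(\ell+k))$. Here $K_\hbar=K+\sum_{j\ge1}\hbar^jK_j$ is a finite sum with smooth coefficients.

Call $[\tilde E_\ell(k)-\hbar^N,\tilde E_\ell(k)+\hbar^N]$ the *window* of $\ell$. Let $\Lambda_{\rm sep}(k)$ consist of the indices whose window meets no other window. Let $\Lambda_{\rm iso}(k)\subset\Lambda_{\rm sep}(k)$ consist of those whose window contains exactly one eigenvalue, counted with multiplicity. For $\ell\in\Lambda_{\rm iso}(k)$ the quasimode is within $2\hbar^N$ of an eigenfunction.

Write $[X]=(2\pi\hbar)^d\int\#X(k)\,dk$. It is shown in [AK2] that $[\Lambda]$ and $[\Lambda_{\rm sep}]$ tend to $\lambda(\mathcal K)$. The main result there is
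$$\liminf_{\hbar\to0}\,[\Lambda_{\rm iso}]\ge\lambda(\mathcal K)-\lambda(H^{-1}(I)\setminus\mathcal K)=(1-O(E^{-1/2}))\,\lambda(\mathcal K).$$

**Later work.** Gomes [G] showed that KAM systems are typically not quantum ergodic. Gomes and Hassell [GH] studied Gevrey one-parameter families in two dimensions. For almost every parameter and almost every KAM torus, they found a semiclassical measure with positive mass on that torus. These papers do not average over a quasimomentum.

On the classical side, Arnold, Kozlov and Neishtadt [AKN] conjectured that for $d\ge3$ the non-torus set generically has relative measure of the order of the perturbation, here $1/E$. See [MNT] for a partial result. Biasco and Chierchia [BC] proved the bound $O(E^{-1}\log^{11d+4}E)$ for $\mathcal L=2\pi\mathbb Z^d$ and a generic class of analytic potentials. For $d=2$ they obtained the bound $O(e^{-E^c})$ at energies comparable to $E$. An extension to convex kinetic energies is outlined in [BBCZ].

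### 1.2 New results

**Theorem A.** *For every $V\in C^\infty(\mathbb T)$ and $\varepsilon>0$, as $E\to\infty$:*

1. $\mathcal E_f(E)=O(E^{-1+\varepsilon})$ *for every $f\in C_c((0,\infty)\times\mathbb R^d)$.*
2. $\liminf_{\hbar\to0}[\Lambda_{\rm iso}]\ge(1-O(E^{-1+\varepsilon}))\,\lambda(\mathcal K)$ *for every $N>2d+2$.*

The proof rests on Theorems B and C below. Let $\varphi_z\in L^2(\mathbb R^d)$ be the normalized Gaussian coherent state at a lift of $z$. The Husimi probability measure of a Bloch wave is
$$d\mu_{n,k}(z)=(2\pi\hbar)^{-d}\Big|\int_{\mathbb R^d}\overline{\varphi_z(y)}\,e^{ik\cdot y}\psi_n(k,y)\,dy\Big|^2d\lambda(z).$$
The measure $d\Pi^\hbar=d\mu_{n,k}(z)\,d\lambda^\hbar(n,k)$ has marginals $\lambda$ and $\lambda^\hbar$. Conditionally on $z$, it is the distribution of $\varphi_z$ over the Bloch waves.

**Theorem B.** *For every $E\in\mathbb R$ and $\varepsilon>0$,*
$$\Pi^\hbar\{z\in\mathcal T,\ H(z)\le E,\ |A^\hbar(n,k)-A(z)|>\varepsilon\}\longrightarrow0 .\tag{1}$$
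*Hence every limit point of $\nu^\hbar$ dominates $A_*(\lambda|_{\mathcal T})$. Moreover, let $X\subset\mathcal T$ be measurable, $I$ a compact interval, and $f\in C_c$ supported in $I\times\mathbb R^d$. Then*
$$\limsup_{\hbar\to0}\Big|\int f\,d\nu^\hbar-\int_Xf\circ A\,d\lambda\Big|\le\|f\|_\infty\,\lambda(H^{-1}(I)\setminus X).\tag{2}$$

**Theorem C.** *For every $V\in C^\infty(\mathbb T)$ and $\varepsilon>0$,*
$$\lambda(\{H\le E\}\setminus\mathcal T')=O(E^{d/2-1+\varepsilon}).$$

The exponent $d/2-1$ cannot be lowered, even with $\mathcal T$ in place of $\mathcal T'$. Take $\mathcal L=2\pi\mathbb Z^d$ and $V=\frac12(q_1^2+q_2^2)$ near $q_1=q_2=0$. Orbits with $(q_1,q_2,p_1,p_2)$ small have closures of dimension at most $d-1$, and they fill measure at least $cE^{d/2-1}$.

**Corollary.**

1. *For the potentials of [BC], $\mathcal E_f(E)=O(E^{-1}\log^{11d+4}E)$. If $d=2$, then $\mathcal E_f(E)=O(e^{-E^c})$ for some $c>0$.*
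2. *Let $I$ be an open interval, and suppose $\bar v=0$ almost everywhere on $H^{-1}(I)\setminus\mathcal T$. Then the Asch–Knauf conjecture holds on $I\times\mathbb R^d$.*

Finally, a very weak random change of the coupling constant gives concentration on individual tori, with no loss and at all energies. Fix an integer $M\ge1$. Let $\mu_{n,k,s}$ and $\Pi^\hbar_s$ belong to the operator $\hat H+s\hbar^MV$, $0\le s\le1$. Let $\mu_z$ be the invariant probability measure of the torus through $z$, and let $\operatorname{dist}$ metrize weak convergence of probability measures.

**Theorem D.** *For every $E$ and $\varepsilon>0$,*
$$\int_0^1\Pi_s^\hbar\{z\in\mathcal G,\ H(z)\le E,\ \operatorname{dist}(\mu_{n,k,s},\mu_z)>\varepsilon\}\,ds\longrightarrow0 .$$

Thus asymptotically all the volume of $\mathcal G$ is carried by eigenfunctions that equidistribute on a single torus. This is an averaged form of Percival's conjecture for $\mathcal G$.

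The full Asch–Knauf conjecture is not proved here.

## 2. Proof of Theorem B

We use the Weyl calculus $\operatorname{Op}$, the Calderón–Vaillancourt and Egorov theorems, Weyl's law and the basic properties of semiclassical measures [Z]. Write
$$B_T=\frac1T\int_0^Te^{it\hat H/\hbar}Be^{-it\hat H/\hbar}\,dt,\qquad \chi_E=1_{(-\infty,E]}(\hat H).$$
Let $\hat v$ act on $\psi_n(k)$ as multiplication by $v_n(k)$. For almost every $k$, all $E_n$ are differentiable at $k$, and the compression of $D+\hbar k$ to each eigenspace is the scalar $v_n(k)$ [AK1].

For a lattice-periodic operator $B$, Plancherel's theorem in $p$ gives
$$\int\|B\varphi_z\|^2d\lambda(z)=(2\pi\hbar)^d\int\|B(k)\|_{\rm HS}^2\,dk .\tag{3}$$

### 2.1 The asymptotic velocity is reached in polynomial time

The next lemma needs no dynamical assumption. It comes from integrating the effective-mass sum rule of solid state physics over $k$.

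**Lemma 1.** $\displaystyle\int\|\chi_E(D_T-\hat v)\varphi_z\|^2d\lambda(z)\le C_E\,\frac{\hbar^{1-d}}T .$

*Proof.* Put $S_n=E_1+\dots+E_n$ and $v_{jm}=\langle\psi_j,(D+\hbar k)\psi_m\rangle$. By Ky Fan's minimum principle, $S_n(k)-\frac n2\hbar^2|k|^2$ is an infimum of affine functions, hence concave. Since $S_n$ is periodic, $nd\hbar^2-\Delta S_n$ is a nonnegative measure on $\mathbb T^*$ of total mass $nd\hbar^2$.

On the open set $\{E_n<E_{n+1}\}$ the function $S_n$ is smooth, and second-order perturbation theory gives
$$nd\hbar^2-\Delta S_n=2\hbar^2\sum_{j\le n<m}\frac{|v_{jm}|^2}{E_m-E_j}.$$
Therefore
$$\int_{\{E_n<E_{n+1}\}}\ \sum_{j\le n<m}\frac{|v_{jm}|^2}{E_m-E_j}\,dk\le\frac{nd}2 .\tag{4}$$

For each $k$, at most $n_\hbar=O(\hbar^{-d})$ eigenvalues are $\le E$. A pair with $E_j<E_m$ and $E_j\le E$ occurs in (4) when $n\le n_\hbar$ is the last index with $E_n=E_j$. Summing (4) over $n\le n_\hbar$ gives
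$$\int\sum_{E_j\le E}\ \sum_{E_m\ne E_j}\frac{|v_{jm}|^2}{|E_m-E_j|}\,dk\le d\,n_\hbar^2 .$$

The $(j,m)$ entry of $D_T-\hat v$ vanishes if $E_j=E_m$. Otherwise it equals $v_{jm}(e^{iw}-1)/(iw)$, where $w=T(E_j-E_m)/\hbar$. Since $|(e^{iw}-1)/w|^2\le2/|w|$, the lemma follows from (3). ∎

### 2.2 A wave packet on one torus

**Lemma 2.** *Let $z$ lie on a Diophantine torus $\Gamma$, let $N\in\mathbb N$ and put $T=\hbar^{-N}$. Then, for $g\in\{p_1,\dots,p_d,V\}$,*
$$\Big\|\Big(\operatorname{Op}(g)_T-\int g\,d\mu_z\Big)\varphi_z\Big\|\longrightarrow0 .$$

*Proof.* We use a symbolic form of the quantum Birkhoff normal form [CdV, Pop]. Here "flat" means vanishing to infinite order on $\Gamma$.

*Step 1: normal form.* Near $\Gamma$ there are symplectic coordinates $(\theta,J)$ with $\Gamma=\{J=0\}$ and $H=K_0(J)+\text{flat}$, where $\nabla K_0(0)$ is Diophantine. This is the classical Birkhoff normal form. It follows from Weinstein's neighbourhood theorem by removing the angles order by order in $J$ and applying Borel's lemma. In the same way, every smooth function is the sum of its $\theta$-average, a bracket $\{K_0,b\}$ and a flat function.

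Let $\#$ and $\star$ be the formal Moyal products in the coordinates $(q,p)$ and $(\theta,J)$. They are the Fedosov products of two flat symplectic connections, both with Weyl curvature equal to the symplectic form. Fedosov products with cohomologous Weyl curvatures are equivalent ([F, Ch. 5]; see also [X, §3]). So there is a formal series of differential operators $S=1+O(\hbar)$ with $S(a\#b)=Sa\star Sb$.

Compose $S$ successively, for $j=1,2,\dots$, with the $\star$-automorphisms $\exp(i\hbar^{j-1}[b_j,\cdot]_\star)$. The $j$-th one changes $SH$ by $\hbar^j\{b_j,H\}+O(\hbar^{j+1})$. We can therefore arrange that every coefficient of $SH$ is a function of $J$ plus a flat function.

Functions of $J$ commute under $\star$. Hence, for $c=c(J)$,
$$[H,S^{-1}c]_\#=\sum_j\hbar^jF_jc,\tag{5}$$
where the $F_j$ are differential operators with flat coefficients.

*Step 2: confinement.* Take $c=\zeta(J/\hbar^\kappa)$, with $\zeta\in C_c^\infty$ equal to $1$ near $0$. Let $a$ be the truncation of $S^{-1}c$ after order $\hbar^{N+1}$. By (5) and Calderón–Vaillancourt, there is $r\geq1$, independent of $\kappa$, such that
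$$\|\operatorname{Op}(a-c)\|\le C\hbar\|c\|_{C^r},$$
$$\|[\hat H,\operatorname{Op}(a)]\|\le C\sum_{j\le N+1}\|F_jc\|_{C^r}+C\hbar^{N+2}\|c\|_{C^r}.$$

Choose $\kappa=1/(4r)$. Flatness gives $\|F_jc\|_{C^r}=O(\hbar^\infty)$, so the commutator is $O(\hbar^{N+7/4})$. Also $\|(1-\operatorname{Op}(c))\varphi_z\|\to0$, because $\kappa<1/2$. Put $\varphi(t)=e^{-it\hat H/\hbar}\varphi_z$. Duhamel's formula now gives
$$\sup_{0\le t\le T}\|(1-\operatorname{Op}(c))\varphi(t)\|\longrightarrow0 .\tag{6}$$

*Step 3: averaging.* Solve the cohomological equation on $\Gamma$ and extend the solution. This gives
$$g=\int g\,d\mu_z+\{H,b\}+w,\qquad b\in C_c^\infty,\quad w|_\Gamma=0,$$
with $b$ and $w$ real. Since $\operatorname{Op}\{H,b\}=\frac i\hbar[\hat H,\operatorname{Op}(b)]+O(\hbar)$, the time average of this operator has norm $O(T^{-1}+\hbar)$.

Energy conservation and ellipticity bound $\|\operatorname{Op}(w)^2\varphi(t)\|$ uniformly. As $w=O(\hbar^\kappa)$ on $\operatorname{supp}c$, we have $\|\operatorname{Op}(w)^2\operatorname{Op}(c)\|\to0$. By (6), uniformly in $t\in[0,T]$,
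$$\|\operatorname{Op}(w)\varphi(t)\|^2=\langle\varphi(t),\operatorname{Op}(w)^2\operatorname{Op}(c)\varphi(t)\rangle+o(1)\longrightarrow0 .\qquad∎$$

### 2.3 Conclusion

Take $T=\hbar^{-d}$. Then
$$\|\chi_{E+1}(\hat v-\bar v(z))\varphi_z\|\le\|\chi_{E+1}(\hat v-D_T)\varphi_z\|+\|(D_T-\bar v(z))\varphi_z\| .$$
The first term on the right tends to $0$ in $L^2(\lambda)$ by Lemma 1. The second tends to $0$ at each $z\in\mathcal T$ by Lemma 2. Also $\|(\hat H-H(z))\varphi_z\|\to0$ for every $z$. Chebyshev's inequality, applied conditionally on $z$, and dominated convergence give (1). No uniformity over the tori is needed.

For (2), write $\int f\,d\nu^\hbar=\int f\circ A^\hbar\,d\Pi^\hbar$. Fix $E>\max I$ and split the integral according to $z$.

- The set $X\cap H^{-1}(I)$ contributes $\int_Xf\circ A\,d\lambda+o(1)$, by (1).
- The set $H^{-1}(I)\setminus X$ contributes at most $\|f\|_\infty\lambda(H^{-1}(I)\setminus X)$ in modulus.
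- The rest of $\{H\le E\}$ contributes $o(1)$, because the energy of $\varphi_z$ concentrates at $H(z)$.
- The set $\{H>E\}$ contributes $o(1)$. Indeed, $\lambda^\hbar\{E_n\le E\}$ and $\Pi^\hbar\{E_n\le E,\ H\le E\}$ both tend to $\lambda\{H\le E\}$, the former by Weyl's law.

This proves Theorem B. ∎

*Proof of the Corollary.* By (2) with $X=\mathcal T$, there are constants $c,C>0$ depending on $f$ such that
$$\mathcal E_f(E)\le2\|f\|_\infty E^{-d/2}\,\lambda(\{cE\le H\le CE\}\setminus\mathcal T).\tag{7}$$
Part 1 now follows from the bounds of [BC].

For part 2, let $\nu^0$ be a limit point of $\nu^\hbar$ and let $0\le\zeta\in C_c^\infty(I)$. For fixed $T$ we have $|v_n|^2\le\|D_T(k)\psi_n\|^2$. Apply Egorov's theorem and the local Weyl law, and then let $T\to\infty$. This gives
$$\int\zeta(e)|v|^2d\nu^0\le\int\zeta(H)|\bar v|^2d\lambda=\int_{\mathcal T}\zeta(H)|\bar v|^2d\lambda .$$
So, over $I$, the nonnegative measure $\nu^0-A_*(\lambda|_{\mathcal T})$ is supported on $\{v=0\}$. Since $|v_n|^2\le2(E_n-\min V)$, no mass escapes to infinite velocity. Weyl's law therefore identifies its energy marginal with that of $\lambda|_{\mathcal T^c}$. ∎

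## 3. A KAM lemma with polynomial constants

We use Pöschel's theorem [Pö] in the following form.

*Let $H^0$ be a nondegenerate quadratic form on $\mathbb R^n$. There are $l_0,C,\epsilon_0$ with the following property. If $F\in C^\infty(\mathbb T^n\times B(0,4))$ and $\|F\|_{C^{l_0}}\le\epsilon\le\epsilon_0$, then $\mathbb T^n\times B(0,2)$ is covered, up to measure $C\sqrt\epsilon$, by Diophantine tori of $H^0+F$ that are graphs of slope at most $1$.*

The next lemma replaces the twist condition by Bruno's weaker condition. Its proof uses two classical devices: Poincaré's replacement of a Hamiltonian by a function of it, and the treatment of frequencies as independent parameters (Moser, Pöschel, Herman, Sevryuk).

**Lemma 3.** *There are $l,a$, depending only on $d$, with the following property. Let $L\ge2$ and $0<r\le L^{-a}$. Let $K(J)$ and $f(\theta,J)$ be smooth on $\mathbb T^d\times B(J_0,1/L)$, with $\|K\|_{C^l}\le L$, $\|f\|_{C^l}\le r^2$ and*
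$$|K''(J_0)\xi|+|\nabla K(J_0)\cdot\xi|\ge|\xi|/L\qquad(\xi\in\mathbb R^d).\tag{8}$$
*Then $\mathbb T^d\times B(J_0,L^{-a})$ is covered, up to measure $L^a\sqrt r$, by Diophantine tori of $K+f$ of the form $J=\mathrm{const}+rY(\theta)$, with $\|Y\|_{C^1}\le5$.*

*Proof.* All exponents $C$ below depend only on $d$, and $a$ is chosen last. We may assume $K(J_0)=0$.

*Reduction to twist.* Put $Q=K''(J_0)$ and $\omega=\nabla K(J_0)$. Work in an orthonormal eigenbasis of $Q$, with eigenvalues $a_j$ and $|a_1|$ minimal. Every two-dimensional subspace meets $\omega^\perp$ nontrivially, so (8) gives $|a_j|\ge1/L$ for $j\ge2$. It also gives $|\omega_1|\ge1/L-|a_1|$. Moreover,
$$\det(Q+\omega\omega^T)=\omega_1^2a_2\cdots a_d+O(L^C|a_1|).$$
Hence $|\det(Q+\beta\omega\omega^T)|\ge L^{-C}$ for some $\beta\in\{0,1\}$.

Replace $K+f$ by $(K+f)+\frac\beta2(K+f)^2$ on a ball of radius $L^{-C}$, and divide by a power of $L$. This only multiplies the vector field by a positive constant on each energy level. So we may assume
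$$|\nabla K|\le\tfrac12,\qquad \|K''(J_0)^{-1}\|\le L^C,\qquad\|f\|_{C^l}\le L^Cr^2 .$$
Then $\nabla K$ has an inverse $\xi\mapsto J(\xi)$ on the double $2B$ of a ball $B$ of radius $L^{-C}$ centred at $\nabla K(J_0)$. Its derivatives of orders $1,\dots,l-1$ are bounded by $L^C$. For $a$ large, $J(B)\supset B(J_0,2L^{-a})$.

*Doubling the dimension.* Regard $\xi$ as an additional action, with conjugate angle $\phi\in\mathbb T^d$. Let $\zeta\in C_c^\infty(2B)$ equal $1$ on $B$, with $\|\zeta\|_{C^l}\le L^C$. Set
$$\tilde H=\xi\cdot Y+\zeta(\xi)\Big(\frac{(K+f)(\theta,J(\xi)+rY)-K(J(\xi))}r-\xi\cdot Y\Big).$$
With $l=l_0+2$, Taylor's formula shows that $\tilde H$ is within $L^Cr$, in $C^{l_0}$, of the fixed nondegenerate form $\xi\cdot Y$. By Pöschel's theorem with $n=2d$, tori of $\tilde H$ cover $\{|Y|\le1,\ \xi\in B\}$ up to measure $L^C\sqrt r$.

On each such torus the first integral $\xi$ is constant. The torus is a Lagrangian graph, so $Y\,d\theta+\xi\,d\phi$ is closed, and $Y$ does not depend on $\phi$. For $\xi\in B$, the graph $J=J(\xi)+rY(\theta)$ is therefore an invariant Lagrangian torus of $K+f$.

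The $\phi$-translations commute with the minimal linear flow on the large torus. In linearizing coordinates they are thus translations by a subtorus. The quotient flow is linear, and its frequencies are $d$ independent integer combinations of the original ones. It is therefore Diophantine.

Finally, for each $|Y|\le1$ the map $\xi\mapsto J(\xi)+rY$ on $B$ covers $B(J_0,L^{-a})$ and has Jacobian at most $L^C$. Fubini's theorem gives the measure bound. ∎

## 4. Proof of Theorem C

As in [BC], we average near simple resonances. The new point is that condition (8) can be verified there for every potential, without any information on the twist.

Fix a small $\varepsilon>0$, let $E$ be large and put $R=E^\varepsilon$. For $|p_0|\le2\sqrt E$ let
$$b(p_0)=\lambda\big((\mathbb T\times B(p_0,1))\setminus\mathcal T'\big).$$
Below, $\ell$ and $m$ range over $\mathcal L^*$. There are two cases.

- **(N)** $|\ell\cdot p_0|\ge R^2$ for all $0<|\ell|\le R$. Put $m=0$ and $\rho=R^2$.
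- **(R)** There is a primitive $m$ with $|m|\le R$ and $|m\cdot p_0|<R^2$. Fix one, and put $\rho=\min\{|\ell\cdot p_0|:|\ell|\le R,\ \ell\notin\mathbb Zm\}$.

We will prove
$$b(p_0)\le E^{-1}\ \text{ in case (N)},\qquad b(p_0)\le E^{-1}+\frac{CR^3}{1+\rho}\ \text{ in case (R)}.\tag{9}$$

This implies the theorem. Independent $m,\ell$ satisfy $|m\wedge\ell|\ge c$, so for $|m|,|\ell|\le R$,
$$\int_{|p_0|\le2\sqrt E,\ |m\cdot p_0|<R^2}\frac{dp_0}{1+|\ell\cdot p_0|}\le CR^2E^{d/2-1}\log E .$$
There are $O(R^{2d})$ such pairs. Hence
$$\lambda(\{H\le E\}\setminus\mathcal T')\le C\int_{|p_0|\le2\sqrt E} b(p_0)\,dp_0\le CR^{2d+5}E^{d/2-1}\log E,$$
and $\varepsilon$ is arbitrary.

The bound (9) is trivial if $\rho<R^2$. From now on $R^2\le\rho\le2R\sqrt E$.

### Step 1. Averaging

Fix a large constant $C_0$ depending only on $\|V\|_\infty$. Let $\mathcal S$ be the class of families of functions $f$ on $\mathbb T\times B(p_0,C_0+1)$ such that $f$ and $p\cdot\partial_pf$ are bounded in every $C^r$, uniformly in $E$ and $p_0$. This class is closed under Poisson brackets.

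Call $f$ *resonant* if its Fourier modes in $q$ lie in $\mathbb Zm$. Let $W$ be the resonant part of $V$.

**Claim.** *For every $n\ge2$ there are a resonant $Z\in\rho^{-2}\mathcal S$ and a symplectic map $\Psi=\mathrm{id}+O(\rho^{-1})$ such that, on $\mathbb T\times B(p_0,C_0)$,*
$$H\circ\Psi=\bar H+O(\rho^{-n}),\qquad \bar H=\tfrac12|p|^2+W+Z .\tag{10}$$
*Both error bounds hold in every $C^r$.*

For $f\in\mathcal S$, let $f^{\rm nr}$ be the sum of its modes with $|\ell|\le R$ and $\ell\notin\mathbb Zm$. Summing over the same modes, put
$$Gf=\sum\frac{\hat f_\ell(p)e^{i\ell\cdot q}}{i\,\ell\cdot p}.$$
The divisors have modulus at least $\rho/2$, and $p\cdot\partial_pGf=G(p\cdot\partial_pf-f)$. Hence $Gf\in\rho^{-1}\mathcal S$. With $L_g=\{g,\cdot\}$ we have $L_{Gf}\frac12|p|^2=-f^{\rm nr}$. The nonresonant modes of $f$ with $|\ell|>R$ contribute an element of $\rho^{-j}\mathcal S$ for every $j$, because $\rho\le E=R^{1/\varepsilon}$.

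Put $e_n(g)=\sum_{i=0}^nL_g^iH/i!$ and start with $g=GV$. The functions $V$ and $V^{\rm nr}$ do not depend on $p$, and $\partial_pg\in\rho^{-2}\mathcal S$. Therefore $e_n(g)\in\frac12|p|^2+W+\rho^{-2}\mathcal S$.

Suppose inductively that $g\in\rho^{-1}\mathcal S$, $L_gH\in\mathcal S$ and
$$e_n(g)=\tfrac12|p|^2+W+Z+f,\qquad f\in\rho^{-j}\mathcal S,\quad j\ge2 .$$
Put $g'=Gf$. Then $g'\in\rho^{-j-1}\mathcal S$ and $L_{g'}H\in\rho^{-j}\mathcal S$. Consequently
$$e_n(g+g')-e_n(g)\in-f^{\rm nr}+\rho^{-j-1}\mathcal S .$$
Adding the resonant part of $f$ to $Z$ completes the induction step.

At $j=n$, let $\Psi$ be the time-one map of $g$. Since $L_g^{n+1}H\in\rho^{-n}\mathcal S$, Taylor's formula gives (10).

Steps 2–4 concern case (R).

### Step 2. Removing near-critical levels

Put $x=m\cdot q/|m|$, $y=m\cdot p/|m|$ and $\eta=p-ym/|m|$. Here $x$ lies on a circle of length $2\pi/|m|$. Then
$$\bar H=\tfrac12|\eta|^2+h,\qquad h=h_0(x,y)+Z(x,y,\eta),\qquad h_0=\tfrac12y^2+W(x).$$
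The flow of $\bar H$ preserves $\eta$, and $(x,y)$ moves by the Hamiltonian $h$. Every derivative of $W$ is bounded uniformly in $m$. Set
$$\sigma=R^2\rho^{-2},\qquad\delta=R\sigma,\qquad\text{so that}\quad E^{-1}\le\delta\le R^{-1}.$$
We have $|y|\le CR^2$ and $\eta\cdot\partial_\eta=p\cdot\partial_p-y\partial_y$. Thus
$$Z=O(\sigma)\quad\text{and}\quad\eta\cdot\partial_\eta Z=O(\sigma)\quad\text{in every }C^r.\tag{11}$$

**Claim.** *There are a constant $C_1$ and a set $\Sigma\subset\mathbb R$ of $O(R)$ points such that*
$$\operatorname{dist}(W(x),\Sigma)\ge C_1\delta\quad\Longrightarrow\quad|W'(x)|\ge\delta\ \text{ and }\ |W''(x)|\le C\,W'(x)^2/\delta .\tag{12}$$

We use polynomial approximation, as in Yomdin's quantitative Sard theory [Y]. Fix an integer $r>1+1/\varepsilon$. Cut the circle into $O(R)$ intervals of length at most $1/R$. On each interval the Taylor polynomial $w$ of $W$ of degree $r$ satisfies $\|W-w\|_{C^2}\le\delta$. Mark the midpoint of the interval and, if $w'\not\equiv0$, all complex zeros of $w'$. Let $\Sigma$ consist of the values of $\operatorname{Re}w$ at the marked points, over all intervals.

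Given $x$, let $x_*$ be the nearest marked point for its interval, and put $s=|x-x_*|\le1$. Factoring $w'$ shows that $|w'|\le2^r|w'(x)|$ on the disc of radius $s$ about $x$, and that $s|w''(x)|\le r|w'(x)|$. In particular,
$$\operatorname{dist}(W(x),\Sigma)\le\delta+2^rs|w'(x)| .$$
With $C_1=2^{r+1}+1$, the hypothesis of (12) gives $s|w'(x)|\ge2\delta$. Hence, at $x$,
$$|W'|\ge|w'|/2\ge\delta,\qquad |W''|\le\delta+\frac{r\,w'^2}{2\delta}\le\frac{(2r+1)W'^2}{\delta}.$$
This proves the claim.

Let $U_j=\{(x,y):\operatorname{dist}(h_0(x,y),\Sigma)>(C_1+j)\delta\}$. For each $x$, the set of $y$ with $(x,y)\notin U_3$ has length $O(R\sqrt\delta)$. Therefore
$$\lambda\{|p-p_0|\le2,\ (x,y)\notin U_3\}\le CR^{5/2}/\rho .\tag{13}$$

Call a point *good* if $|p-p_0|\le2$ and $(x,y)\in U_3$. Along its $\bar H$-orbit, $h_0$ varies by $O(\sigma)=o(\delta)$, so the orbit stays in $U_2$. Also $y^2$ varies by at most $4\|V\|_\infty+1$. For $C_0$ large, the orbit thus stays in $|p-p_0|\le C_0-1$.

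On $U_1$, (11) and (12) give
$$\begin{aligned}y^2\le2\delta&\quad\Longrightarrow\quad|h_x|\ge\delta/2,\quad |h_{xx}|\le Ch_x^2/\delta,\\ y^2\ge\delta&\quad\Longrightarrow\quad|h_y|\ge|y|/2 .\end{aligned}\tag{14}$$
So the $(x,y)$-orbit of a good point is a regular closed curve.

### Step 3. Derivatives of orbit averages

Label nearby closed curves by $e=h$ and $\eta$. Let $\tau$ be the period and put $\langle a\rangle=\tau^{-1}\oint a\,dt$. Take a smooth $\zeta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and define
$$X=\frac{\zeta(y^2/\delta)}{h_x}\,\partial_x+\frac{1-\zeta(y^2/\delta)}{h_y}\,\partial_y .$$
Then $Xh=1$, and (14) gives $|X|+|\operatorname{div}X|\le C/\delta$ on $U_1$. Transporting the curves along $X$ and along $\partial_\eta-h_\eta X$ gives
$$\partial_e\oint a\,dt=\oint\operatorname{div}(aX)\,dt,\qquad\partial_\eta\oint a\,dt=\oint\big(\partial_\eta a-\operatorname{div}(ah_\eta X)\big)\,dt .$$
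Applying these formulas also to $a=1$, we obtain
$$|\nabla_{e,\eta}\langle a\rangle|\le C\|a\|_{C^1}/\delta .\tag{15}$$

The component of the mean velocity orthogonal to $m$ is $u=\eta+\langle\partial_\eta Z\rangle$. Hence
$$\Xi:=\big(\bar H-\tfrac12|u|^2,\ u\big)=\Big(e-\langle\eta\cdot\partial_\eta Z\rangle-\tfrac12|\langle\partial_\eta Z\rangle|^2,\ \ \eta+\langle\partial_\eta Z\rangle\Big).$$
By (11) and (15),
$$\frac{\partial\Xi}{\partial(e,\eta)}=\mathrm{Id}+O(\sigma/\delta)=\mathrm{Id}+O(1/R).\tag{16}$$

### Step 4. Action–angle variables

Below, $E^{\pm C}$ denotes a power whose exponent may depend on the number of derivatives considered, but not on the order $n$ in (10). This is legitimate because any fixed number of derivatives of $Z$ are bounded by $1$ once $E\ge E_0(n)$.

Complete $m=m_1$ to a basis $m_1,\dots,m_d$ of $\mathcal L^*$ with lengths $O(R)$. Put $\phi_j=m_j\cdot q$ and $p=\sum P_jm_j$. These coordinates are symplectic, and $\bar H$ does not depend on $\phi_2,\dots,\phi_d$.

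Near the orbit of a good point, let $t$ be the time from a fixed transversal segment in the $(\phi_1,P_1)$-plane. Action–angle variables are
$$J_1=\frac1{2\pi}\oint P_1\,d\phi_1,\qquad\theta_1=\frac{2\pi t}\tau,$$
$$J_j=P_j,\qquad\theta_j=\phi_j-\int_0^t\big(\partial_{P_j}\bar H-\langle\partial_{P_j}\bar H\rangle\big)\,dt'\qquad(j\ge2).$$

By (14), $|\nabla_{\phi_1,P_1}\bar H|\ge E^{-C}$ on an $E^{-C}$-neighbourhood of the curve. The curve is therefore covered by at most $E^C$ boxes of size $E^{-C}$ in which nearby level curves are graphs over one coordinate. In each box, $\pm dt$ is the differential of that coordinate divided by a partial derivative of $\bar H$ of modulus at least $E^{-C}$.

It follows that all the integrals above have derivatives bounded by $E^C$, and that $\partial J_1/\partial\bar H=\tau/2\pi\ge E^{-C}$. The chart has Jacobian $1$, so its inverse obeys bounds of the same kind. We obtain a chart on $\mathbb T^d\times B(J_0,E^{-C})$ in which $\bar H=K(J)$ and $\|K\|_{C^l}\le E^C$.

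Let $\omega=\nabla K$. Then $m_j\cdot\langle\dot q\rangle=\omega_j$ for $j\ge2$, while $m_1\cdot\langle\dot q\rangle$ is $\omega_1$ times the winding number of the curve. So $u$ is a fixed linear function of $\omega$, of norm at most $E^C$. By (16) and the definition of $\Xi$,
$$E^{-C}|\xi|\le|\partial_J\Xi\,\xi|\le E^C\big(|\nabla K\cdot\xi|+|K''\xi|\big).$$
Thus (8) holds with $L=E^C$.

In case (N), call every point with $|p-p_0|\le2$ good. There $\bar H$ depends only on $p$ and has Hessian $\mathrm{Id}+O(\rho^{-2})$. The same conclusions hold with a linear chart.

### Step 5. Persistence and type of the tori

We apply Lemma 3 to $H\circ\Psi$ in these charts. Each application covers a ball of radius $E^{-C}$ about a good point, up to measure $E^C\sqrt r$. At most $E^C$ such balls cover all good points.

First choose $r=E^{-N_1}$, with $N_1$ so large that $r\le L^{-a}$ and the total loss is at most $E^{-1}$. Then choose $n$ in (10) so large that the perturbation in each chart, whose $C^l$ norm is $O(E^C\rho^{-n})$, is at most $r^2$. This is possible because $\rho\ge E^{2\varepsilon}$.

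The map $\Psi$ preserves $\lambda$, and $\Psi^{-1}$ sends $\mathbb T\times B(p_0,1)$ into $\mathbb T\times B(p_0,2)$. Together with (13), this proves (9), once we know that the tori obtained lie in $\mathcal T'$.

For $N_1$ large, each of these tori is $o(1)$-close in $C^1$ to a torus of $\bar H$, and homotopic to it. There are three possibilities.

- In case (N), the torus is a graph.
- Suppose the $(x,y)$-curve is contractible. Then $m\cdot q$ has a real-valued lift on the torus, so $m\cdot\bar v=0$.
- Otherwise the curve passes over a maximum point of $W$. There $y^2>2\delta$, by (12). Hence $y^2\ge\delta+2(\max W-W)$ along the whole curve. Since $W'^2\le2\|W''\|_\infty(\max W-W)$, we get $|h_x|\le C|h_y|$. The torus of $\bar H$ is thus a graph of bounded slope, and the nearby torus of $H$ is a graph too.

This proves Theorem C. ∎

## 5. Proofs of Theorems A and D

We need an identity familiar from Mather theory [M]. Let $\Gamma=\{p=c+\nabla u(q)\}$ be a Diophantine graph of energy $e$, and let $\mu$ be any invariant probability measure on $\{H=e\}$. On this energy level $|p|^2=|c+\nabla u(q)|^2$. Invariance gives $\int p\cdot\nabla u\,d\mu=0$. Hence
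$$\frac12\int|p-c-\nabla u|^2d\mu=\int|p|^2d\mu-c\cdot\!\int p\,d\mu=2e-2\int V\,d\mu-c\cdot\!\int p\,d\mu .\tag{17}$$

In particular, *two Diophantine graphs with the same energy and the same velocity $v$ coincide.* Indeed, for the first graph and the invariant measure of the second, (17) equals $(c_2-c_1)\cdot v$. Exchanging the graphs changes the sign. Both quantities are nonnegative, so both vanish.

### Proof of Theorem A

Part 1 follows from (7) and Theorem C.

For part 2, fix $E$ and let $k$ range over a bounded fundamental domain. Let $\mathcal N$ be the set of $(n,k)$ for which $E_n(k)$ lies in the window of some $\ell\in\Lambda_{\rm sep}(k)$. These windows are disjoint. Each contains an eigenvalue, and contains at least two unless $\ell\in\Lambda_{\rm iso}(k)$. Thus
$$[\Lambda_{\rm iso}]\ge2[\Lambda_{\rm sep}]-\lambda^\hbar(\mathcal N).\tag{18}$$

We show that most eigenvalues in a window have nearly the velocity of the corresponding KAM torus. There are $O(\hbar^{-2d})$ relevant pairs $(n,\ell)$, all with $n=O(\hbar^{-d})$. Fix one and put $g=E_n-\tilde E_\ell$. Let $0\le\zeta\in C_c^\infty(\mathbb R^d)$ equal $1$ on the fundamental domain.

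By the proof of Lemma 1, $\Delta E_n=\Delta S_n-\Delta S_{n-1}$ is a measure of total variation $O(n\hbar^2)$ per cell. So on $\operatorname{supp}\zeta$ the gradient of $g$ is bounded, and $\Delta g$ has total variation $O(\hbar^{-d})$. Put $F(t)=\max(-\hbar^N,\min(t,\hbar^N))$. Integration by parts gives
$$\int_{|g|\le\hbar^N}\zeta|\nabla g|^2=\int\zeta\,\nabla (F\circ g)\cdot\nabla g=-\int F(g)\,(\zeta\,\Delta g+\nabla\zeta\cdot\nabla g)=O(\hbar^{N-d}).$$
Since $\nabla g=\hbar\big(v_n(k)-\nabla K_\hbar(\hbar(\ell+k))\big)$, summing over the pairs yields
$$\int_{\mathcal N}\operatorname{dist}\big(A^\hbar(n,k),A(\mathcal K)\big)^2d\lambda^\hbar\le O(\hbar^{N-2d-2})+o(1)\longrightarrow0 .$$

Now apply (2) with $X=\mathcal T'$ to functions $0\le f\le1$ that equal $1$ near the compact set $A(\mathcal K)$. Letting $f$ decrease to the indicator of $A(\mathcal K)$, we get
$$\limsup_{\hbar\to0}\lambda^\hbar(\mathcal N)\le\lambda\big(\mathcal T'\cap A^{-1}(A(\mathcal K))\big)+\lambda(\{H\le3E\}\setminus\mathcal T').$$

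On $\mathcal K$ we have $m\cdot\bar v\ne0$ for all $m\in\mathcal L^*\setminus\{0\}$. So a torus in $\mathcal T'$ with the energy and velocity of a torus in $\mathcal K$ is a graph, and by the uniqueness above it equals that torus. The first term on the right is therefore $\lambda(\mathcal K)$. With (18) and $[\Lambda_{\rm sep}]\to\lambda(\mathcal K)$, this gives
$$\liminf_{\hbar\to0}\,[\Lambda_{\rm iso}]\ge\lambda(\mathcal K)-\lambda(\{H\le3E\}\setminus\mathcal T').$$
Theorem C and $\lambda(\mathcal K)\asymp E^{d/2}$ finish the proof. ∎

### Proof of Theorem D

We vary the eigenvalues in the coupling constant as well as in $k$. The use of such an external parameter follows [Ha, G, GH].

Lemma 1 holds uniformly in $s$. Lemma 2 holds for each $s$, with the same proof applied to the formal symbol $H+s\hbar^MV$.

The sum $S_n$ is concave in $s$, and $|\partial_sS_n|\le n\hbar^M\|V\|_\infty$. Second-order perturbation theory therefore gives the analogue of (4):
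$$\int_0^1 1_{\{E_n<E_{n+1}\}}\sum_{j\le n<m}\frac{|\langle\psi_j,V\psi_m\rangle|^2}{E_m-E_j}\,ds\le n\hbar^{-M}\|V\|_\infty .$$
For almost every $(k,s)$ all eigenvalues are differentiable in $s$. The compression of $V$ to each eigenspace is then a scalar $V_n$. So, after integration in $s$, Lemma 1 holds for $V$ and $V_n$ in place of $D$ and $v_n$, with bound $C\hbar^{1-d-M}/T$.

Take $T=\hbar^{-d-M}$ and argue as in §2.3. We obtain
$$(E_n,v_n,V_n)-\Big(H(z),\ \bar v(z),\ \int V\,d\mu_z\Big)\longrightarrow0\tag{19}$$
in $d\Pi^\hbar_s\,ds$-measure on $\{z\in\mathcal T,\ H(z)\le E\}$.

Fix $z\in\mathcal G$, and take any sequence of eigenfunctions with $\hbar\to0$ along which the difference in (19) tends to zero. Their Husimi measures are tight. Any limit $\mu$ is an invariant probability measure on $\{H=H(z)\}$ that gives $p$ and $V$ the same integrals as $\mu_z$.

Apply (17) to the graph through $z$. Its right side has the same value for $\mu$ as for $\mu_z$, namely $0$. So $\mu$ is supported on that graph, and unique ergodicity gives $\mu=\mu_z$.

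Thus, for each $z\in\mathcal G$, we have $\operatorname{dist}(\mu_{n,k,s},\mu_z)\le\varepsilon$ as soon as $\hbar$ and the difference in (19) are small enough, depending on $z$. Every sequence $\hbar\to0$ has a subsequence along which (19) holds in conditional probability for almost every $z$. Dominated convergence in $z$ completes the proof. ∎

## References

- [AK1] J. Asch, A. Knauf, *Motion in periodic potentials*, Nonlinearity 11 (1998), 175–200.
- [AK2] J. Asch, A. Knauf, *Quantum transport on KAM tori*, Comm. Math. Phys. 205 (1999), 113–128.
- [AKN] V. I. Arnold, V. V. Kozlov, A. I. Neishtadt, *Mathematical Aspects of Classical and Celestial Mechanics*, 3rd ed., Springer, 2006.
- [BBCZ] S. Barbieri, L. Biasco, L. Chierchia, D. Zaccaria, *Singular KAM theory for convex Hamiltonian systems*, arXiv:2507.12101.
- [BC] L. Biasco, L. Chierchia, *Singular KAM theory*, arXiv:2309.17041.
- [CdV] Y. Colin de Verdière, *Quasi-modes sur les variétés riemanniennes*, Invent. Math. 43 (1977), 15–52.
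- [F] B. Fedosov, *Deformation Quantization and Index Theory*, Akademie Verlag, 1996.
- [G] S. Gomes, *KAM Hamiltonians are not quantum ergodic*, arXiv:1811.07718.
- [GH] S. Gomes, A. Hassell, *Semiclassical scarring on tori in KAM Hamiltonian systems*, arXiv:1811.11346.
- [Ha] A. Hassell, *Ergodic billiards that are not quantum unique ergodic*, Ann. of Math. 171 (2010).
- [M] J. Mather, *Action minimizing invariant measures for positive definite Lagrangian systems*, Math. Z. 207 (1991), 169–207.
- [MNT] A. Medvedev, A. Neishtadt, D. Treschev, *Lagrangian tori near resonances of near-integrable Hamiltonian systems*, Nonlinearity 28 (2015).
- [Pop] G. Popov, *Invariant tori, effective stability, and quasimodes with exponentially small error terms I, II*, Ann. Henri Poincaré 1 (2000).
- [Pö] J. Pöschel, *Integrability of Hamiltonian systems on Cantor sets*, Comm. Pure Appl. Math. 35 (1982), 653–696.
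- [X] P. Xu, *Fedosov ∗-products and quantum momentum maps*, Comm. Math. Phys. 197 (1998); arXiv:q-alg/9608006.
- [Y] Y. Yomdin, *The geometry of critical and near-critical values of differentiable mappings*, Math. Ann. 264 (1983), 495–515.
- [Z] M. Zworski, *Semiclassical Analysis*, American Mathematical Society, 2012.
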